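\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Db}{\overline{D}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\step}[1]{\smallskip\noindent\fbox{\textbf{#1}}\,:}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{lemmaletter}[theoremletter]{Lemma}
\theoremstyle{definition}
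\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{The Plateau problem for the Weingarten equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Plateau problem for all uniformly elliptic Weingarten equations of minimal type: every rectifiable Jordan curve in $\R^3$ bounds a disc which satisfies the equation away from isolated branch points of even order. There are no interior branch points if the total curvature of the curve is at most $6\pi$. When the equation is smooth, the disc is immersed up to the boundary for an open dense set of smooth curves, and this can fail without uniform ellipticity. In place of a variational principle we use a mod $2$ count of spinors, which is computed by unknotting the curve in $\R^4$.
\end{abstract}

\maketitle

\section{Introduction}
Consider an oriented surface immersed in $\R^3$, and denote its principal curvatures by $k_1\geq k_2$. We study the \textit{Weingarten equation}
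\begin{equation}\label{eq-W}
k_2=f(k_1),
\end{equation}
where $f:[0,+\infty)\to\R$ is a Lipschitz function. We assume that the equation is \textit{uniformly elliptic},
\begin{equation}\label{eq-UE}
-\frac1\Lambda\leq f'\leq-\Lambda\quad\text{a.e., for some }\Lambda\in(0,1),
\end{equation}
and of \textit{minimal type},
\begin{equation}\label{eq-MT}
f(0)=0.
\end{equation}
The choice $f(k)=-k$ gives minimal surfaces. The choice $f(k)=-ck$, with $c>0$, gives the surfaces with constant negative ratio of principal curvatures, whose asymptotic lines meet at a constant angle.

Several rigidity theorems for minimal surfaces have been carried over to this fully nonlinear setting. Sa Earp and Toubiana \cite{ST} and Fern\'andez and Mira \cite{FM} studied the rotational examples and the halfspace theorem. Fern\'andez, G\'alvez and Mira \cite{FGM} proved a Bernstein theorem for multigraphs, and Espinar and Mesa \cite{EM} characterized the catenoids of the theory.

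Much less is known about existence. Barbieri, G\'alvez, Lian and Zhang \cite{BGLZ} solved the Dirichlet problem over strictly convex domains. Benedetti \cite{Ben} extended their result to continuous boundary data, and solved the exterior Dirichlet problem with zero data under an interior sphere condition. These results concern graphs, where the comparison principle is available. The parametric theory for fully nonlinear equations in \cite{GS,Smi} deals with locally convex surfaces and requires a barrier, whereas solutions of \eqref{eq-W}-\eqref{eq-UE}-\eqref{eq-MT} are saddle shaped. For a constant ratio of principal curvatures, Skopenkov and Yorov \cite{SY} describe the Plateau problem as widely open and as a model of the cases out of reach of known methods. They solve it for certain analytic curves with convex projection, when the ratio is sufficiently close to $-1$.

In this paper we prove the analogue of the theorem of Douglas and Rad\'o \cite{Dou,Rad}: \textit{for every $f$ satisfying \eqref{eq-UE}-\eqref{eq-MT}, every rectifiable Jordan curve in $\R^3$ bounds a conformal disc solving \eqref{eq-W}} (Theorem \ref{thm-plateau}). The curve may be knotted, and the equation need not be close to the minimal one. As in the classical theorem, isolated branch points are allowed. Ours all have even order, and this makes them exceptional. They do not occur if the total curvature of the curve is at most $6\pi$ (Corollary \ref{cor-6pi}). Moreover, \textit{if $f$ is smooth on $(0,+\infty)$, then an open dense set of smooth Jordan curves bound solutions which are immersed up to the boundary} (Theorem \ref{thm-generic}). This last statement is false in general without \eqref{eq-UE} (Remark \ref{rem-sharp}). We do not prove that branch points can be avoided for every curve. For minimal surfaces this is the theorem of Osserman and Gulliver \cite{Oss,Gul}, whose proof uses area minimization.

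In Section \ref{sec-spinor} we use the spinor representation of surfaces (see \cite{KS,Fr}) to turn \eqref{eq-W} into a nonlinear Beltrami system. Prescribing the unit tangent of the boundary is a linear condition on the spinor, of the type studied by Bohle and Pinkall \cite{BP}. We couple it with the arclength of the boundary. In this formulation the boundary map is automatically monotone. Section \ref{sec-estimates} contains the a priori estimates.

In Section \ref{sec-degree} we count the solutions of a regularized problem modulo $2$. Degree theory for minimal surfaces goes back to Tomi and Tromba \cite{TT}, Tromba \cite{Tro} and White \cite{Whi}, and the parity that we find agrees with Tromba's Morse equality, in which branched discs have even weight. A knotted curve cannot be deformed to a circle in $\R^3$. We therefore realize our problem as the fixed part, under an involution, of a problem for pairs of spinors in $\R^4$, where the deformation is possible.

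In Section \ref{sec-plateau} we remove the regularization. Section \ref{sec-generic} concerns generic curves. It is an index count in the spirit of B\"ohme and Tromba \cite{BT}, with Lipschitz estimates in place of the Sard--Smale theorem, because the equation is not differentiable at umbilics and branch points.

\section{The spinor form of the Weingarten equation}\label{sec-spinor}
Throughout, $D$ is the open unit disc, with coordinate $z=x+iy=re^{i\theta}$. We write $H$ and $K$ for the mean and Gaussian curvatures, and $q=(k_1-k_2)/2$, so that $K=H^2-q^2$. The map $k\mapsto(k-f(k))/2$ is a bi-Lipschitz bijection of $[0,+\infty)$. Hence \eqref{eq-W}-\eqref{eq-UE}-\eqref{eq-MT} can be written as
\begin{equation}\label{eq-g}
H=g(q),\qquad g(0)=0,\qquad |g'|\leq\mu:=\frac{1-\Lambda}{1+\Lambda}<1.
\end{equation}

For $s,t\in\C^2$ put
\[
Js=(-\bar s_2,\bar s_1),\qquad \omega(s,t)=s_1t_2-s_2t_1.
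\]
Then $J^2=-1$, $\omega(s,Js)=|s|^2$ and $\omega(Js,Jt)=\overline{\omega(s,t)}$. We identify $\R^4$ with the complex $2\times2$ matrices commuting with $J$, with squared norm $\det$. Its unit sphere is $SU(2)$. We identify $\R^3$ with the traceless ones. The reflection of $\R^4$ in $\R^3$ is $a^\sharp=-a^*$.

The complexification of $\R^4$ is the space of all complex $2\times2$ matrices, with conjugation $M\mapsto JMJ^{-1}$. Let $s\otimes t$ be the matrix $v\mapsto\omega(t,v)s$. Its trace is $\omega(t,s)$, its conjugate is $Js\otimes Jt$, and the complex bilinear scalar product satisfies
\begin{equation}\label{eq-product}
\langle s\otimes t,s'\otimes t'\rangle=\tfrac12\,\omega(s,s')\,\omega(t,t').
\end{equation}
In particular, a map $X$ into $\R^4$ with $X_z=s\otimes t$ is weakly conformal, and $|X_x|=|X_y|=|s||t|$.

\begin{lemma}\label{lem-spinor}
Let $s$ be a $C^1$ map from a disc to $\C^2$ such that $s_{\bar z}=ihJs$, with $h$ real. Then there is a map $X$ into $\R^3$ with $X_z=s\otimes s$. Where $\lambda:=|s|^2$ is positive, $X$ is a conformal immersion with metric $\lambda^2|dz|^2$, and
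\[
N=\frac i\lambda(s\otimes Js+Js\otimes s),\qquad H=\frac{2h}{\lambda},\qquad q=\frac{2|\omega(s,s_z)|}{\lambda^2}.
\]
\end{lemma}
\begin{proof}
The vector $N$ is real and traceless. By \eqref{eq-product}, it has length one and is orthogonal to $s\otimes s$. We have $(s\otimes s)_{\bar z}=h\lambda N$. This is real, so $X$ exists. The formula for $H$ follows from $X_{z\bar z}=\frac12\lambda^2HN$. Finally, the Hopf differential $Q=\langle X_{zz},N\rangle$ has modulus $\frac12\lambda^2q$, and \eqref{eq-product} gives $Q=-i\omega(s,s_z)$.
\end{proof}

We choose the identification of $\R^3$ so that $(X_x,X_y,N)$ is positively oriented. By the lemma, the Weingarten equation becomes
\begin{equation}\label{eq-beltrami}
s_{\bar z}=\cH_g(s,s_z),\qquad \cH_g(s,\xi):=\frac i2|s|^2\,g\!\left(\frac{2|\omega(s,\xi)|}{|s|^4}\right)Js,
\end{equation}
where $\cH_g(0,\xi)=0$. From \eqref{eq-g} and $|\omega(s,\xi)|\leq|s||\xi|$ we get
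\begin{equation}\label{eq-lip}
\cH_g(s,0)=0,\quad |\cH_g(s,\xi)-\cH_g(s,\xi')|\leq\mu|\xi-\xi'|,\quad |\partial_s\cH_g|\leq C\frac{|\xi|}{|s|}.
\end{equation}

\begin{lemma}\label{lem-boundary}
Let $X_z=s\otimes t$ at a point $z\in\partial D$, and let $T\in\R^4$ be a unit vector. Then $izs=TJt$ if and only if $|s|=|t|$ and $X_\theta=|t|^2T$.
\end{lemma}
\begin{proof}
We have $X_\theta=iz\,s\otimes t-i\bar z\,Js\otimes Jt$, so $X_\theta(Jt)=iz|t|^2s$. An element of $\R^4$ is determined by its value on one nonzero vector of $\C^2$. This proves the lemma for $t\neq0$, and the case $t=0$ is trivial.
\end{proof}

Since $\cH_g$ is not smooth, we first work with an approximation. A \textit{regularization} is a map
\[
\cG(z,s,\xi)=\chi(z,|s|)\,\cH_{\tilde g}(s,\xi).
\]
Here $\tilde g$ is smooth, vanishes near $0$ and satisfies $|\tilde g'|\leq\mu$. The function $\chi$ is smooth, takes values in $[0,1]$, and vanishes when $|z|$ is close to $1$ or $|s|$ is close to $0$. Such a $\cG$ is smooth, and it is odd in $(s,\xi)$.

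By a \textit{smooth Jordan curve} we mean a $C^\infty$ embedding $\gamma:\R/2\pi\Z\to\R^d$. We denote its length by $L$, its total curvature by $\TC(\gamma)$, and its unit tangent by $T$. We treat two problems together.
\begin{itemize}
\item In $\cP_3(\gamma,\cG)$ we have $d=3$, and $\cG$ is a regularization. The unknown is $\psi=s:\Db\to\C^2$, and we set $t=s$.
\item In $\cP_4(\gamma)$ we have $d=4$ and $\cG=0$. The unknown is $\psi=(s,t):\Db\to\C^4$.
\end{itemize}
In both cases define $\lambda$ and the nondecreasing function $\phi$ by
\begin{equation}\label{eq-phi}
\lambda=\tfrac12(|s|^2+|t|^2),\qquad \int_0^{\phi(\theta)}|\gamma'|=\int_0^\theta\lambda|_{\partial D}.
\end{equation}
With $\theta_j=2\pi j/3$, the equations are
\begin{align}
\psi_{\bar z}&=\cG(z,\psi,\psi_z)&&\text{in }D,\label{eq-P1}\\
izs&=T(\phi)Jt&&\text{on }\partial D,\label{eq-P2}\\
\phi(\theta_j)&=\theta_j&&\text{for }j=1,2,3.\label{eq-P3}
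\end{align}
A solution defines a map $X:\Db\to\R^d$ with $X_z=s\otimes t$. Lemma \ref{lem-boundary} gives $X_\theta=\lambda T(\phi)=(\gamma\circ\phi)'$, and we fix the constant of integration so that
\begin{equation}\label{eq-trace}
X=\gamma\circ\phi\quad\text{on }\partial D.
\end{equation}

For a unit vector $T\in\R^d$, define $R_Ts=TJs$ if $d=3$, and $R_T(s,t)=(TJt,T^\sharp Js)$ if $d=4$. Since $T^\sharp=-T^{-1}$, the map $R_T$ is an antiunitary involution, and \eqref{eq-P2} is equivalent to
\begin{equation}\label{eq-R}
\psi=(iz)^{-1}R_{T(\phi)}\psi.
\end{equation}

\section{A priori estimates}\label{sec-estimates}
We use two classical facts. The first is the isoperimetric inequality of Beckenbach and Rad\'o.

\begin{lemmaletter}[\cite{BR}]\label{lem-iso}
Let $\Omega$ be a piecewise smooth Jordan domain. If $\lambda\geq0$ is continuous on $\overline\Omega$ and $\log\lambda$ is subharmonic in $\Omega$, then $4\pi\int_\Omega\lambda^2\leq(\int_{\partial\Omega}\lambda)^2$.
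\end{lemmaletter}

The second holds because the norm of the Beurling transform on $L^p(\C,\C^l)$ tends to $1$ as $p\to2$. The half-plane case follows by the reflection $v(\bar w)=\overline{v(w)}$.

\begin{lemmaletter}[see \cite{AIM}]\label{lem-CZ}
There is $\epsilon_0>0$, depending only on $\mu$, such that the following holds for $|p-2|\leq\epsilon_0$. Let $v$ be a compactly supported $W^{1,p}$ map into $\C^l$, defined either on $\C$, or on the closed upper half-plane with real values on the real axis. If $|v_{\bar w}|\leq\mu|v_w|+\beta$, then $\|\nabla v\|_{L^p}\leq C\|\beta\|_{L^p}$.
\end{lemmaletter}

From now on $p\in(2,2+\epsilon_0]$ is fixed, small enough for Lemma \ref{lem-gauss} below, and $\alpha=1-2/p$. Both depend only on $\Lambda$. We also set $C_0=2(1+\mu^2)/(1-\mu^2)$.

\begin{lemma}\label{lem-geometry}
Let $\psi$ be a smooth solution of $\cP_3(\gamma,\cG)$ or $\cP_4(\gamma)$.
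\begin{itemize}
\item[(i)] The function $\log\lambda$ is subharmonic, $\lambda(z)\leq L/(\pi(1-|z|))$, and $\int_D\lambda^2\leq L^2/4\pi$.
\item[(ii)] If $\Omega\subset D$ is open, every closed ball containing $X(\partial\Omega)$ contains $X(\Omega)$.
\item[(iii)] If $d=3$, then $N$ is smooth in $D$, $|\nabla N|^2\leq C_0|K|\lambda^2$, and the measure $\Delta\log\lambda$ has mass at most $\TC(\gamma)-2\pi$.
\end{itemize}
\end{lemma}
\begin{proof}
If $d=4$, then $\psi$ is holomorphic. If $d=3$, then $s$ is holomorphic near each of its zeros. Elsewhere $H=\chi\tilde g(q)$, so that $|H|\leq\mu q$ and $\Delta\log\lambda=-K\lambda^2\geq0$. In both cases $\log\lambda$ is subharmonic. Since $\int_{\partial D}\lambda=L>0$ and $|s|=|t|$ on $\partial D$, the zeros of $s$ and $t$ are isolated in $D$. The Poisson formula and Lemma \ref{lem-iso} give the rest of (i).

The function $|X-x_0|^2$ has no local maximum where $X$ is harmonic and nonconstant, nor where $X$ is an immersion into $\R^3$ with $K\leq0$. This proves (ii).

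For (iii), note that $N$ depends only on the point $[s]\in\C P^1$, so it extends smoothly across the zeros of $s$. Moreover $|\nabla N|^2=2\lambda^2(H^2+q^2)\leq C_0|K|\lambda^2$. At boundary points where $\lambda>0$ we have $1+\partial_r\log\lambda=\kappa_g\lambda\leq\kappa\lambda$, where $\kappa_g$ and $\kappa$ are the geodesic curvature and the curvature of $\gamma$. Hence the smooth subharmonic function $u_\epsilon=\frac12\log(\lambda^2+\epsilon)$ satisfies
\[
\int_D\Delta u_\epsilon\leq\int_{\partial D}\frac{\lambda^2}{\lambda^2+\epsilon}(\kappa\lambda-1)\,d\theta.
\]
Since $\log\lambda$ is subharmonic, $\lambda>0$ a.e.\ on $\partial D$. We conclude by letting $\epsilon\to0$.
\end{proof}

In the next two lemmas, $\gamma_n$ are smooth Jordan curves such that
\begin{equation}\label{eq-curves}
\sup_n\|\gamma_n'\|_{L^\infty}<+\infty,\qquad\gamma_n\to\gamma\text{ uniformly},\qquad\gamma\text{ is injective},
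\end{equation}
and $\psi_n$ is a smooth solution of $\cP_3(\gamma_n,\cG_n)$ or of $\cP_4(\gamma_n)$. The regularizations $\cG_n$ are arbitrary.

\begin{lemma}\label{lem-CL}
The maps $X_n$ and $\phi_n$ are equicontinuous, and $\int_{D\cap B_\delta(z_0)}\lambda_n^2\to0$ as $\delta\to0$, uniformly in $n$ and in $z_0\in\Db$.
\end{lemma}
\begin{proof}
This is the Courant--Lebesgue argument. By the Cauchy--Schwarz inequality,
\[
\int_\delta^{\sqrt\delta}\Big(\int_{D\cap\partial B_r(z_0)}\lambda_n\Big)^2\frac{dr}r\leq2\pi\int_D\lambda_n^2\leq C.
\]
So for some $r\in(\delta,\sqrt\delta)$ the inner integral is at most $C|\log\delta|^{-1/2}$. Put $\Omega=D\cap B_r(z_0)$ and $I=\partial D\cap B_r(z_0)$. If $I\neq\emptyset$, its endpoints have nearby images under $X_n$. By \eqref{eq-curves} the maps $\gamma_n^{-1}$ are equicontinuous, so the length of $\phi_n(I)$ is close to $0$ or to $2\pi$. By \eqref{eq-P3} it is at most $4\pi/3$. Thus $\phi_n(I)$ is short, and $\int_{\partial\Omega}\lambda_n$ is uniformly small. Lemma \ref{lem-geometry}(ii) and Lemma \ref{lem-iso} finish the proof.
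\end{proof}

We now straighten the boundary condition near a point $z_0\in\partial D$. Write $z=z_0e^{iw}$, with $\operatorname{Im}w\geq0$. Extend $T$ to a smooth unit vector field near $X(z_0)\in\R^d$. The antiunitary involutions of $\C^l$ form the homogeneous space $U(l)/O(l)$. So near $X(z_0)$ there is a smooth unitary matrix function $U$ such that $U^{-1}R_TU$ is complex conjugation. By \eqref{eq-trace} and \eqref{eq-R}, the map
\begin{equation}\label{eq-v}
v=(iz)^{1/2}\,U(X)^{-1}\psi
\end{equation}
is real on the real axis.

\begin{lemma}\label{lem-W1p}
The sequence $\psi_n$ is bounded in $W^{1,p}_{\rm loc}(D)$. If $\gamma$ is a smooth Jordan curve and $\gamma_n\to\gamma$ in $C^\infty$, then $\psi_n$ is bounded in $W^{1,p}(D)$.
\end{lemma}
\begin{proof}
We drop the index $n$. We have $|\psi_{\bar z}|\leq\mu|\psi_z|$, and $\psi$ is locally bounded by Lemma \ref{lem-geometry}(i). Multiplying by a cutoff function and applying Lemma \ref{lem-CZ}, we obtain the first claim.

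For the second, Lemma \ref{lem-CL} shows that \eqref{eq-v} is defined on a half-disc independent of $n$, with uniform bounds on $U$. Since $|\nabla X|\leq C|v|^2$, every cutoff function $\eta$ satisfies
\[
|(\eta v)_{\bar w}|\leq\mu|(\eta v)_w|+C|v|^2|\eta v|+C_\eta|v|.
\]
Choose $p_1\in[2-\epsilon_0,2)$ with $p_1^*=2p_1/(2-p_1)\geq3p$. By Lemma \ref{lem-CZ} and the inequalities of Sobolev and H\"older,
\[
\|\eta v\|_{L^{p_1^*}}\leq C\|v\|^2_{L^4(\operatorname{supp}\eta)}\|\eta v\|_{L^{p_1^*}}+C_\eta\|v\|_{L^4}.
\]
If the support of $\eta$ is small, Lemma \ref{lem-CL} allows us to absorb the first term on the right. Hence $|v|^3$ is bounded in $L^p$ near $z_0$. We conclude by applying Lemma \ref{lem-CZ} with exponent $p$.
\end{proof}

\begin{lemma}\label{lem-reg}
Let $\psi\in W^{1,p}$ solve \eqref{eq-P1} near $z_0\in\Db$. Assume either that $\cG$ is as in $\cP_3$ or $\cP_4$, or that $\psi(z_0)\neq0$ and $\cG=\cH_{\tilde g}$, with $\tilde g$ a $\mu$-Lipschitz function vanishing at $0$. If $z_0\in\partial D$, assume also \eqref{eq-P2} and \eqref{eq-trace} for a smooth Jordan curve. Then $\psi\in W^{2,p}$ near $z_0$. If $\cG$ is smooth near $(z_0,\psi(z_0),\psi_z(z_0))$, then $\psi$ is smooth near $z_0$.

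The estimates depend only on the data and on the local $W^{1,p}$ norm of $\psi$. For $\cG=\cH_{\tilde g}$ they also involve a lower bound for $|\psi(z_0)|$, and the $W^{2,p}$ estimate is independent of $\tilde g$.
\end{lemma}
\begin{proof}
Let $v$ be given by \eqref{eq-v} if $z_0\in\partial D$. Otherwise let $v=\psi$ and $w=z$. Then $v_{\bar w}=G(w,X,v,v_w)$. By \eqref{eq-lip}, $G$ is $\mu$-Lipschitz in its last variable, and Lipschitz in the others with constant $C(1+|v_w|)$. Let $\partial_1$ be the derivative in the real direction, and let $u$ be a difference quotient of $v$ in this direction. In the boundary case $u$ is real on the axis. Since $X$ is Lipschitz,
\begin{equation}\label{eq-dq}
|u_{\bar w}|\leq\mu|u_w|+V(1+|u|),\qquad V\text{ bounded in }L^p.
\end{equation}
For a cutoff function $\eta$ supported in a disc of radius $r$, Lemma \ref{lem-CZ} gives
\[
\|\nabla(\eta u)\|_{L^p}\leq C\|V\|_{L^p}(1+\|\eta u\|_{L^\infty})+C_\eta\|u\|_{L^p}.
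\]
As $\|\eta u\|_{L^\infty}\leq Cr^\alpha\|\nabla(\eta u)\|_{L^p}$, taking $r$ small yields $\partial_1v\in W^{1,p}$. Now $v_w=\partial_1v-G(w,X,v,v_w)$. By the contraction principle, $v_w$ is a locally Lipschitz function of $(w,X,v,\partial_1v)$, smooth where $G$ is smooth. Hence $v\in W^{2,p}$.

If $G$ is smooth and $v\in W^{j+1,p}$, then the difference quotients of $\partial_1^jv$ again satisfy \eqref{eq-dq}. The same argument gives $v\in W^{j+2,p}$, and we conclude by induction.
\end{proof}

\section{Counting the solutions modulo two}\label{sec-degree}
We recall the mod $2$ degree and the index of the Riemann--Hilbert problem.

\begin{theoremletter}[see \cite{Sma}]\label{thm-smale}
Let $F$ be a smooth section of a Hilbert bundle over a separable Hilbert manifold. Assume that $F^{-1}(0)$ is compact and that the linearization at each zero is Fredholm of index $0$. Then the parity $\#F$ of the number of zeros of a small generic perturbation of $F$ is well defined. If all the zeros of $F$ are nondegenerate, $\#F$ is the parity of their number. Moreover, $\#F$ is constant in smooth families over $[0,1]$ whose total zero set is compact.
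\end{theoremletter}

\begin{lemmaletter}[\cite{MS}, Theorem C.1.10]\label{lem-RH}
Let $R$ be a contractible loop of antiunitary involutions of $\C^l$, let $u:\partial D\to\Sp^1$, and put $S=uR$. Then the operator $\partial_{\bar z}$, acting on Sobolev maps $v:D\to\C^l$ with $v=Sv$ on $\partial D$, is Fredholm of real index $l(1+\deg u)$.
\end{lemmaletter}

The next lemma is the familiar principle that an involution of a finite set has as many fixed points, modulo $2$, as the set has elements.

\begin{lemma}\label{lem-involution}
Let $F$ be as in Theorem \ref{thm-smale}, and let $\iota$ be a smooth involution of the bundle which preserves $F$. Let $F^\iota$ be the induced section of the invariant subbundle over the fixed manifold. If $F^\iota$ has index $0$, then $\#F^\iota=\#F$.
\end{lemma}
\begin{proof}
We use small perturbations which have finite-dimensional range in charts, cut off and averaged over $\iota$. Fredholm maps are locally proper. Hence, in a fixed invariant neighborhood of $F^{-1}(0)$, such perturbations keep the zero set compact and change neither count.

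By the Sard--Smale theorem, a first perturbation makes the zeros of $F^\iota$ nondegenerate, and so finite in number. At each of them, the linearization of $F$ is the direct sum of an invertible invariant part and an anti-invariant part of index $0$. In equivariant coordinates, add a cutoff of a small finite rank linear map of the anti-invariant variables. This makes the second part invertible and leaves $F^\iota$ unchanged. The fixed zeros are now nondegenerate for $F$, so the other zeros form a compact set on which $\iota$ acts freely. A last perturbation, supported away from the fixed manifold, makes them nondegenerate as well. They occur in pairs.
\end{proof}

\begin{theorem}\label{thm-regularized}
For every smooth Jordan curve $\gamma$ in $\R^3$ and every regularization $\cG$, the problem $\cP_3(\gamma,\cG)$ has a smooth solution.
\end{theorem}
\begin{proof}
We define a count for both $\cP_3$ and $\cP_4$, and show that it equals $1$.

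\step{The Fredholm problem} The closedness of $\gamma$ creates $d$ relations among the equations. To compensate, we add an unknown $a\in\R^d$ with $|a|<1$, and put $T_a=(T+a)/|T+a|$. Let $\mathcal B$ be the set of pairs $(\psi,a)$ such that $\psi\in W^{3,2}(D)$ satisfies \eqref{eq-P3}. Condition \eqref{eq-P3} prescribes positive values for the integrals of $\lambda$ over three disjoint arcs, so $\mathcal B$ is a submanifold of codimension $3$. Put
\[
S=(iz)^{-1}R_{T_a(\phi)},\qquad F(\psi,a)=\big(\psi_{\bar z}-\cG(z,\psi,\psi_z),\ (\psi-S\psi)|_{\partial D}\big).
\]
This is a smooth section of the bundle over $\mathcal B$ with fibre
\[
W^{2,2}(D)\times\{v\in W^{5/2,2}(\partial D):Sv=-v\}.
\]

At a zero of $F$ we have $a=0$. Indeed, the map $X$ is defined on $\Db$ and $X_\theta=\lambda T_a(\phi)$. Therefore $\int T_a|\gamma'|=0=\int T|\gamma'|$. On the other hand,
\[
\langle T_a-T,a\rangle=(|T+a|+1)(1-\langle T_a,T\rangle)\geq0.
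\]
Hence $T_a\equiv T$. So $a$ is parallel to every tangent of $\gamma$, which forces $a=0$. The zeros of $F$ are thus the solutions of our problem, and they are smooth by Lemma \ref{lem-reg}.

The function $\phi$ has one more derivative than $\psi|_{\partial D}$. So, up to compact terms, the linearization in $\psi$ at a zero is
\[
v\mapsto(v_{\bar z}-Mv_z,\ v-Sv),
\]
where $M$ is real linear, $|M|\leq\mu$, and $M=0$ near $\partial D$. This problem stays elliptic as $M$ is scaled to $0$. The loop $R_{T(\phi)}$ is contractible, since $\Sp^{d-1}$ is simply connected. By Lemma \ref{lem-RH} the displayed operator has index $0$, and so $F$ has index $d-3$.

If $d=3$, then $F$ is equivariant under $s\mapsto-s$. If $d=4$, it is equivariant under $(s,t)\mapsto(cs,\bar ct)$, for $|c|=1$. Both actions are free. We obtain sections $F_3(\gamma,\cG)$ and $F_4(\gamma)$ of index $0$ on the quotients. By Lemmas \ref{lem-W1p} and \ref{lem-reg} their zero sets are compact. The same holds for the family $\rho\cG$, $\rho\in[0,1]$, and along smooth isotopies of $\gamma$. In particular
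\begin{equation}\label{eq-homotopy}
\#F_3(\gamma,\cG)=\#F_3(\gamma,0).
\end{equation}

\step{The count in $\R^4$} Every smooth Jordan curve in $\R^4$ is smoothly isotopic to a circle. To compute $\#F_4(\gamma)$, we may therefore assume that $\gamma(\theta)=e^{i\theta}$ in a plane identified with $\C$.

For any solution, $X$ is harmonic, so it takes values in this plane. It is weakly conformal, maps $\partial D$ to itself with degree one, and fixes three boundary points. Hence it is the identity. The constant null vector $X_z$ can be written as $s_0\otimes t_0$ with $|s_0|=|t_0|=1$, and $(s_0,t_0)$ is a solution by Lemma \ref{lem-boundary}. Any other solution is $(cs_0,c^{-1}t_0)$, with $c$ holomorphic, nowhere zero, and of modulus one on $\partial D$. So $c$ is constant, and $F_4$ has exactly one zero.

Let $(\dot s,\dot t,\dot a)$ be in the kernel of the linearization of $F$ at $(s_0,t_0,0)$. There is a harmonic map $\dot X$ with $\dot X_z=\dot s\otimes t_0+s_0\otimes\dot t$. Linearizing $X_\theta=\lambda T_a(\phi)$ gives
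\[
\dot X_\theta=(\dot\phi\,T)'+\dot a-\langle\dot a,T\rangle T.
\]
Integrating and pairing with $\dot a$, we find $\dot a=0$. Up to a constant, then, $\dot X=\dot\phi\,T$ on $\partial D$, so $\dot X$ takes values in the plane. Since $\langle\dot X_z,X_z\rangle=0$, it is a holomorphic vector field on $D$. It is tangent to $\partial D$, hence a quadratic polynomial, and it has three zeros by \eqref{eq-P3}. Thus $\dot X=0$, which means that $(\dot s,\dot t)=(cs_0,-ct_0)$ with $c$ holomorphic. By \eqref{eq-P2}, $c$ is imaginary on $\partial D$, hence constant. So the kernel is the tangent line of the orbit, and the zero of $F_4$ is nondegenerate. We conclude that $\#F_4(\gamma)=1$ for every $\gamma$.

\step{From $\R^4$ to $\R^3$} Let $\gamma$ lie in $\R^3$. Then $(T_a)^\sharp=T_{a^\sharp}$. Hence the involution
\[
\iota(s,t,a)=(t,s,a^\sharp),
\]
which acts on the fibres by exchanging the two copies of $\C^2$, preserves $F$. It descends to the quotient by the circle. The orbit of $(s,t,a)$ is fixed if and only if $a\in\R^3$ and $t=cs$ for a constant $c$ of modulus one. Such an orbit contains exactly two points with $s=t$, and they differ by the sign of $s$. At these points the invariant part of the fibre is the diagonal. Therefore $F_4(\gamma)^\iota=F_3(\gamma,0)$. By Lemma \ref{lem-involution} and \eqref{eq-homotopy}, $\#F_3(\gamma,\cG)=1$.
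\end{proof}

\section{On the Plateau problem}\label{sec-plateau}
In this section we remove the regularization. We first make the notion of solution precise.

\begin{definition}
Let $\Gamma\subset\R^3$ be an oriented Jordan curve. A \textit{Weingarten disc spanning $\Gamma$} is a map $X\in C^0(\Db,\R^3)\cap C^1(D,\R^3)$ such that:
\begin{itemize}
\item $X|_{\partial D}$ is an orientation preserving homeomorphism onto $\Gamma$;
\item outside a set $Z\subset D$ without accumulation points in $D$, the map $X$ is a conformal $C^2$ immersion which satisfies \eqref{eq-W} for the orientation given by $X_x\times X_y$;
\item near each $z_0\in Z$ one has $X_z=(z-z_0)^b\Phi(z)$, where $\Phi$ is continuous, $\Phi(z_0)\neq0$, and $b=b(z_0)$ is a positive integer.
\end{itemize}
We call $z_0\in Z$ a \textit{branch point of order $b$}.
\end{definition}

The structure of the branch points will come from the similarity principle.

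\begin{lemmaletter}[\cite{MS}, Theorem 2.3.5; \cite{BN}]\label{lem-similarity}
Let $v\in W^{1,p}_{\rm loc}(\Omega,\C^l)$, with $\Omega\subset\C$ open and connected.
\begin{itemize}
\item[(i)] If $|v_{\bar z}|\leq V|v|$ with $V\in L^p_{\rm loc}$, then locally $v$ is the product of an invertible complex matrix function of class $W^{1,p}$ and a holomorphic map.
\item[(ii)] If $l=1$ and $|v_{\bar z}|\leq\mu|v_z|+V|v|$ with $V$ locally bounded, then either $v\equiv0$ or the zeros of $v$ are isolated.
\end{itemize}
\end{lemmaletter}

The Gauss--Bonnet formula only bounds the potential $h$ of Lemma \ref{lem-spinor} in $L^2$, which is not enough for (i). The quasiregularity of the Gauss map gives the missing integrability. We write $\Jac N=\langle N,N_x\times N_y\rangle$.

\begin{lemma}\label{lem-gauss}
If $p-2$ is small enough in terms of $C_0$, then every $N\in W^{1,2}_{\rm loc}(\Omega,\Sp^2)$ satisfying $|\nabla N|^2\leq-2C_0\Jac N+M^2$, for some constant $M\geq0$, belongs to $W^{1,p}_{\rm loc}(\Omega)$.
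\end{lemma}
\begin{proof}
The claim is local, so we may assume that $\int_\Omega|\Jac N|<2\pi$. For a disc $B_r\Subset\Omega$, let $\ell=\int_{\partial B_r}|\nabla N|$. If $N$ is smooth, then $\int_{B_r}\Jac N$ is within $C\ell^2$ of a multiple of $4\pi$. Indeed, this is trivial for $\ell\geq1$. For $\ell<1$ the boundary loop lies in a cap of radius $\ell$, on which the area form has a primitive bounded by $C\ell$. Smooth maps are dense in $W^{1,2}(B_r,\Sp^2)$ by \cite{SU}, so the same holds for our $N$, for each centre and almost every $r$. Hence $|\int_{B_r}\Jac N|\leq C\ell^2$.

Given $B_{2R}\Subset\Omega$, choose such an $r\in(R,2R)$ with $\ell\leq R^{-1}\int_{B_{2R}}|\nabla N|$. Then $u=|\nabla N|+M$ satisfies
\[
\frac1{R^2}\int_{B_R}u^2\leq C\Big(\frac1{R^2}\int_{B_{2R}}u\Big)^2,
\]
with $C$ depending only on $C_0$. By Gehring's lemma \cite[Chapter V]{Gia}, this reverse H\"older inequality implies $u\in L^p_{\rm loc}$ for some $p>2$ depending only on $C$.
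\end{proof}

The total curvature of a nonsmooth curve is understood as the supremum of the total curvatures of its inscribed polygons.

\begin{theorem}\label{thm-plateau}
Let $f$ be a Lipschitz function satisfying \eqref{eq-UE}-\eqref{eq-MT}, and let $\Gamma\subset\R^3$ be an oriented rectifiable Jordan curve of length $L$. Then there exists a Weingarten disc $X$ spanning $\Gamma$. It has area at most $L^2/4\pi$, it is of class $C^{2,\alpha}_{\rm loc}$ in $D\setminus Z$, all its branch points have even order, and
\begin{equation}\label{eq-GB}
\int|K|\,dA+2\pi\sum_{z_0\in Z}b(z_0)\leq\TC(\Gamma)-2\pi.
\end{equation}
If $\Gamma$ is smooth, then $X\in C^{1,\alpha}(\Db)$ and $X_z=P^2\,\sigma\otimes\sigma$, where $P$ is a monic polynomial with all its roots in $\Db$, and $\sigma\in W^{1,p}(D,\C^2)$ has no zeros in $\Db$. Away from the roots of $P$, the map $X$ is a $C^{2,\alpha}$ immersion up to the boundary.
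\end{theorem}
\begin{proof}
Let $\gamma$ be an injective Lipschitz parametrization of $\Gamma$. Take inscribed polygons, move their vertices slightly to make them simple, and round their corners. This gives smooth Jordan curves $\gamma_n$ satisfying \eqref{eq-curves}, with $\limsup L_n\leq L$ and $\limsup\TC(\gamma_n)\leq\TC(\Gamma)$. If $\Gamma$ is smooth, we take instead a smooth embedding $\gamma$ and any sequence $\gamma_n\to\gamma$ in $C^\infty$.

Choose regularizations $\cG_n=\chi_n\cH_{g_n}$ such that $g_n\to g$ uniformly and $\chi_n=1$ on $\{|z|\leq1-\epsilon_n,\ |s|\geq\epsilon_n\}$, with $\epsilon_n\to0$. By Theorem \ref{thm-regularized}, $\cP_3(\gamma_n,\cG_n)$ has a solution $s_n$.

\step{Convergence} By Lemmas \ref{lem-CL} and \ref{lem-W1p}, along a subsequence $X_n\to X$ and $\phi_n\to\phi$ uniformly, while $s_n\to s\in W^{1,p}_{\rm loc}(D)$ locally uniformly. Then $X_z=s\otimes s$ in $D$, $X=\gamma\circ\phi$ on $\partial D$, and the area bound follows from Lemma \ref{lem-geometry}(i). By Lemma \ref{lem-reg}, on the open set $\{s\neq0\}$ the $s_n$ are locally bounded in $W^{2,p}$, and so they converge in $C^1_{\rm loc}$. There $s$ solves \eqref{eq-beltrami}, and $X$ is a $C^{2,\alpha}$ conformal immersion satisfying \eqref{eq-W}.

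Since $X$ is not constant, $s(z_1)\neq0$ for some $z_1\in D$. The value $\log\lambda_n(z_1)$ is at most the Poisson integral of $\log\lambda_n$, and $\int_{\partial D}\log^+\lambda_n\leq L_n$. Hence $\int_{\partial D}\log^-\lambda_n\leq C$. For every arc $I\subset\partial D$, Jensen's inequality gives
\[
\|\gamma_n'\|_{L^\infty}\,|\phi_n(I)|\geq\int_I\lambda_n\geq|I|\,e^{-C/|I|}.
\]
So $\phi$ is strictly increasing, and $X|_{\partial D}$ is a homeomorphism onto $\Gamma$.

\step{Interior branch points} The subharmonic functions $\log\lambda_n$ are locally bounded above, and bounded at $z_1$. So a subsequence converges in $L^1_{\rm loc}$, necessarily to $\log\lambda$. In particular $s\neq0$ a.e., and the measures $\Delta\log\lambda_n$ converge weakly to $\Delta\log\lambda$, with locally bounded mass.

By Lemma \ref{lem-geometry}(iii), the $N_n$ are bounded in $W^{1,2}_{\rm loc}(D)$. They converge a.e.\ to the normal $N$ of $X$, so $N\in W^{1,2}_{\rm loc}(D)$. On the set $\{s\neq0\}$, which has full measure,
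\[
|\nabla N|^2\leq-C_0K\lambda^2=-C_0\Jac N,\qquad |s_{\bar z}|=\tfrac12\lambda|H||s|\leq|\nabla N||s|.
\]
Lemma \ref{lem-gauss} gives $\nabla N\in L^p_{\rm loc}$. By Lemma \ref{lem-similarity}(i), the zeros of $s$ are isolated. Near each of them $s=(z-z_0)^m\sigma_0$, with $\sigma_0\in W^{1,p}$ and $\sigma_0(z_0)\neq0$. Thus $z_0$ is a branch point of order $2m$.

The measure $\Delta\log\lambda$ has an atom of mass $4\pi m$ at such a point, and equals $|K|\,dA$ elsewhere. Then \eqref{eq-GB} follows from Lemma \ref{lem-geometry}(iii) and the lower semicontinuity of the mass.

\step{Smooth curves} Now $s_n\to s\in W^{1,p}(D)$ uniformly on $\Db$, by Lemma \ref{lem-W1p}. So $X\in C^{1,\alpha}(\Db)$, and $s$ satisfies \eqref{eq-phi}, \eqref{eq-P2} and \eqref{eq-P3}. The $N_n$ are bounded in $W^{1,2}(D)$. Hence $N\in W^{1,2}(D)$, and its trace is orthogonal to $T(\phi)$.

Let $z_0\in\partial D$. Near $X(z_0)$ choose a smooth map $O$ into $SO(3)$ with $Oe_3=T$ along $\Gamma$, and put $\hat N=O(X)^{-1}N$. Since $\nabla X$ is bounded, $\hat N$ satisfies the inequality of Lemma \ref{lem-gauss} in the coordinate $w$. It maps the real axis to the equator. Extend it by reflecting in the axis and in the equator, which preserves the sign of the Jacobian. Lemma \ref{lem-gauss} gives $\nabla\hat N\in L^p$ near $w=0$.

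The map $v$ of \eqref{eq-v}, extended by reflection, satisfies $|v_{\bar w}|\leq C(1+|\nabla\hat N|)|v|$. By Lemma \ref{lem-similarity}(i), the factorization $s=(z-z_0)^m\sigma_0$ holds at boundary points too. So $s$ has finitely many zeros in $\Db$, and $s=P\sigma$. The last assertion follows from Lemma \ref{lem-reg}.
\end{proof}

\begin{corollary}\label{cor-6pi}
If $\TC(\Gamma)\leq6\pi$, then $\Gamma$ is spanned by a Weingarten disc which is an immersion on $D$.
\end{corollary}
\begin{proof}
A branch point would contribute at least $4\pi$ to \eqref{eq-GB}, forcing $K\equiv0$. Then $N$ would be constant, and $X$ would be a holomorphic map into a plane, injective on $\partial D$. By the argument principle such a map has no branch points.
\end{proof}

The corollary applies to some knotted curves. For minimal surfaces, a nonvariational proof of a similar statement was given by Desideri and Jakob \cite{DJ}.

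\section{Immersed solutions for generic curves}\label{sec-generic}
In this section we assume that $f$, and hence $g$, is smooth on $(0,+\infty)$. Let $\mathcal K$ be the space of smooth Jordan curves in $\R^3$, with the $C^\infty$ topology. It is a Baire space.

A \textit{branched solution} for $\gamma\in\mathcal K$ is a solution $s=P\sigma$ of \eqref{eq-beltrami}, \eqref{eq-P2} and \eqref{eq-P3}, with $P$ and $\sigma$ as in Theorem \ref{thm-plateau} and $\deg P\geq1$. We will show that few curves admit one. The planar curves form a closed nowhere dense subset of $\mathcal K$, so we can leave them aside.

\begin{lemma}\label{lem-regularpart}
Let $s$ be a branched solution for a nonplanar curve. Let $D^*$ be $D$ with the zeros of $s$ and the umbilics removed. Then $D^*$ is open, connected and of full measure. There is an open arc $I\subset\partial D$ without zeros or umbilics, and $s$ is smooth on $D^*\cup I$.
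\end{lemma}
\begin{proof}
Away from the zeros of $s$ we have $Q\in W^{1,p}_{\rm loc}$ and $H=g(2|Q|/\lambda^2)$. The Codazzi equation $Q_{\bar z}=\frac12\lambda^2H_z$ gives, locally,
\[
|Q_{\bar z}|\leq\tfrac\mu2(|Q_z|+|Q_{\bar z}|)+C|Q|.
\]
Note that $dN=0$ at umbilics, and that $N$ is continuous on $\Db$. Since $\gamma$ is not planar, $N$ is not constant on $\partial D$. So $Q\not\equiv0$, and the umbilics are isolated in $D\setminus s^{-1}(0)$ by Lemma \ref{lem-similarity}(ii). For the same reason, some point of $\partial D\setminus s^{-1}(0)$ is not an umbilic. Smoothness follows from Lemma \ref{lem-reg}.
\end{proof}

Fix such a solution. Let $z_1^0,\dots,z_k^0$ be the roots of its polynomial $P^0$, with multiplicities $m_1,\dots,m_k$. We consider nearby solutions of the same \textit{type}. This means that $P=\prod(z-z_j)^{m_j}$, where $\mathbf z=(z_1,\dots,z_k)$ is close to $\mathbf z^0$, and $z_j\in\partial D$ if and only if $z_j^0\in\partial D$. We regard $\phi$ as a separate unknown. By Lemma \ref{lem-boundary}, the equations are
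\begin{align}
&\sigma_{\bar z}=\frac i2\bar P^2|\sigma|^2\,g\!\left(\frac{2|\omega(\sigma,\sigma_z)|}{|P|^2|\sigma|^4}\right)J\sigma&&\text{in }D,\label{eq-E1}\\
&\tau:=2\operatorname{Re}\Big(iz\,\frac P{\bar P}\,\frac{\sigma\otimes\sigma}{|\sigma|^2}\Big)=T(\phi)&&\text{on }\partial D,\label{eq-E2}\\
&|\gamma'(\phi)|\,\phi'=|P\sigma|^2,\qquad\phi(\theta_j)=\theta_j&&\text{on }\partial D.\label{eq-E3}
\end{align}
If $|z|=|z_j|=1$, then $(z-z_j)/\overline{(z-z_j)}=-zz_j$. So $P/\bar P$ is smooth on $\partial D$. Each interior root contributes $2m_j$ to its degree, and each boundary root contributes $m_j$. At a point of $\partial D$, the map $\sigma\mapsto\tau$ is $SU(2)$-equivariant, hence a submersion onto $\Sp^2$. Its fibre over $T$ is the punctured real plane $\{\sigma=(izP)^{-1}\bar P\,R_T\sigma\}$.

To keep the roots fixed, choose diffeomorphisms $\Psi_{\mathbf z}$ of $\Db$, smooth in $\mathbf z$, with $\Psi_{\mathbf z^0}=\mathrm{id}$ and $\Psi_{\mathbf z}(z_j^0)=z_j$. We take $\Psi_{\mathbf z}$ to be a translation near each interior root and a rotation near each boundary root. Then $P\circ\Psi_{\mathbf z}=e_{\mathbf z}P^0$, where $e_{\mathbf z}$ is nowhere zero and smooth in $(z,\mathbf z)$. We compose $\sigma$, $\phi$ and the equations with $\Psi_{\mathbf z}$, and keep the same letters. In local coordinates for $\mathbf z$, the unknown $u=(\mathbf z,\sigma,\phi-\theta)$ lies in
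\[
E=\R^{k'}\times W^{1,p}(D,\C^2)\times C^1(\partial D),
\]
where $k'$ counts the interior roots twice and the boundary roots once. We project \eqref{eq-E2} onto the plane bundle $\tau^\perp$ of the fixed solution. The system then takes values in
\[
E'=L^p(D,\C^2)\times W^{1-1/p,p}(\partial D,\tau^\perp)\times C^0(\partial D)\times\R^3.
\]

Equations \eqref{eq-E2} and \eqref{eq-E3} define $C^1$ maps of $(u,\gamma)\in E\times C^3$. Equation \eqref{eq-E1} is a pointwise relation among $\mathbf z$, $\sigma$ and $\nabla\sigma$. By \eqref{eq-g}, it is Lipschitz in $\nabla\sigma$, and Lipschitz in $(\mathbf z,\sigma)$ with constant $C|\nabla\sigma|$, \textit{uniformly up to the roots of $P^0$}. It is smooth near the values taken by the fixed solution at each point of $D^*$.

Differentiating \eqref{eq-E1} pointwise, we obtain a linearized system $\cL\dot u+\cL'\dot\gamma=0$, with $\cL:E\to E'$ bounded. The first component of $\cL$ acts on $\dot\sigma$ by
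\[
\mathcal D\dot\sigma=\dot\sigma_{\bar z}-M\dot\sigma_z-A\dot\sigma,\qquad|M|\leq\mu,\quad A\in L^p.
\]
Whenever $|v_{\bar z}|\leq\mu|v_z|+\beta$, we have
\begin{equation}\label{eq-apriori}
\|v\|_{W^{1,p}}\leq C\big(\|\beta\|_{L^p}+\|(\partial_\sigma\tau)v\|_{W^{1-1/p,p}}+\|v\|_{L^p}\big).
\end{equation}
To see this, subtract an extension of the component of $v|_{\partial D}$ orthogonal to $\ker\partial_\sigma\tau$. Then localize, straighten the boundary condition by a unitary matrix of class $C^1$, and apply Lemma \ref{lem-CZ}.

By \eqref{eq-apriori}, the operators $v\mapsto(v_{\bar z}-\rho Mv_z,(\partial_\sigma\tau)v)$ are semi-Fredholm for $\rho\in[0,1]$. So they all have the index given by Lemma \ref{lem-RH} for $\rho=0$. The operator $\dot\phi\mapsto\dot\phi'$ has index $0$, and the remaining terms of $\cL$ are compact. Hence $\cL$ is Fredholm, and
\begin{equation}\label{eq-index}
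\operatorname{ind}\cL=\sum_{z_j\in D}(2-4m_j)+\sum_{z_j\in\partial D}(1-2m_j)-3\leq-4.
\end{equation}

\begin{lemma}\label{lem-V}
Let $\nu=\dim\ker\cL$. There is a space $\mathcal V$ of smooth variations $\dot\gamma$, of dimension $\nu+1$, such that $\cL'\dot\gamma\notin\operatorname{Im}\cL$ for every nonzero $\dot\gamma\in\mathcal V$.
\end{lemma}
\begin{proof}
By \eqref{eq-index}, the cokernel of $\cL$ has dimension at least $\nu+4$. Let $\mathcal A$ be the space of continuous functionals on $E'$ which vanish on $\operatorname{Im}\cL$ and on $\cL'\dot\gamma$ for all smooth $\dot\gamma$. It suffices to prove that $\dim\mathcal A\leq3$.

An element of $\mathcal A$ has a first component $\zeta\in L^{p'}(D,\C^2)$. We associate with it the real functional
\begin{equation}\label{eq-functional}
\dot\sigma\mapsto\int_D\langle\zeta,\mathcal D\dot\sigma\rangle,\qquad\dot\sigma\in C_c^\infty(D^*\cup I,\C^2).
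\end{equation}
Given such a $\dot\sigma$, let $Y$ be the induced variation of $\lambda\tau=X_\theta$ on $\partial D$. It is supported in $I$. If $\int Yd\theta=0$, there is a smooth periodic $\dot\gamma$ with $(\dot\gamma\circ\phi)'=Y$, because $\phi$ is a smooth diffeomorphism on $I$. The normal and tangential parts of this identity are the linearizations of \eqref{eq-E2} and \eqref{eq-E3}, with $\dot{\mathbf z}=0$ and $\dot\phi=0$. Thus
\[
\cL(0,\dot\sigma,0)+\cL'\dot\gamma=(\mathcal D\dot\sigma,0,0,0).
\]
So all the functionals \eqref{eq-functional} vanish on one subspace of codimension at most $3$. It remains to show that an element of $\mathcal A$ is zero if \eqref{eq-functional} vanishes identically.

Use the frame $(\sigma,J\sigma)/|\sigma|$. By \eqref{eq-E1}, $M$ vanishes on $\C\sigma$ and takes values in $\C J\sigma$. So the principal part of $\mathcal D$ consists of two diagonal blocks, each a real elliptic $2\times2$ system. Extend the coefficients smoothly across $I$, keeping this form, and extend $\zeta$ by zero. Then $\mathcal D^*\zeta=0$ on a connected open set containing $D^*$, so $\zeta$ is smooth there.

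Apply to each block of $\mathcal D^*$ its cofactor operator. The four real components of $\zeta$ then satisfy, locally,
\[
|L_i\zeta_i|\leq C(|\zeta|+|\nabla\zeta|),
\]
where the $L_i$ are real scalar elliptic operators of second order with smooth coefficients. Such a system has the unique continuation property. Indeed, for a function $\rho$ without critical points, the Carleman estimate with phase $e^{c\rho}$ holds for each $L_i$ once $c$ is large \cite[Chapter VIII]{Hor}, and the four estimates can be added. Since $\zeta$ vanishes on an open set, $\zeta=0$ on $D^*$, hence a.e.\ in $D$.

Finally, the last three components of $\cL$ are jointly surjective. Variations $\dot\sigma=c\sigma$, with $c$ a real function, do not change $\tau$. They adjust the three integral conditions needed to solve the linearization of \eqref{eq-E3} for $\dot\phi$. Variations orthogonal to $\sigma$ do not change $\lambda$, and they produce every $\dot\tau$. Hence the other components of our element of $\mathcal A$ vanish as well.
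\end{proof}

\begin{proposition}\label{prop-meagre}
The curves which admit a branched solution form a meagre subset of $\mathcal K$.
\end{proposition}
\begin{proof}
Keep the notation above, and let $\Pi:E\to\R^\nu$ be a bounded linear map which is injective on $\ker\cL$. We claim that any two solutions $(u,\gamma)$, $(\tilde u,\tilde\gamma)$ in a small bounded neighborhood $\mathcal U$ of the fixed one satisfy
\begin{equation}\label{eq-lipschitz}
\|\gamma-\tilde\gamma\|_{C^3}\leq C\big(|\Pi(u-\tilde u)|+\operatorname{dist}_{C^3}(\gamma-\tilde\gamma,\mathcal V)\big).
\end{equation}

Suppose not. Then there are two sequences of solutions, both converging to the fixed one, which violate \eqref{eq-lipschitz} with $C=n$. Let $(\dot u_n,\dot\gamma_n)$ be their differences, normalized to have norm one in $E\times C^3$. Then $\Pi\dot u_n\to0$. Along a subsequence, $\dot\gamma_n\to\dot\gamma\in\mathcal V$ in $C^3$, the $\dot{\mathbf z}_n$ converge, and $\dot\sigma_n$, $\dot\phi_n$ converge uniformly, the former also weakly in $W^{1,p}$.

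Since \eqref{eq-E2} and \eqref{eq-E3} are $C^1$, the last three components of $\cL\dot u_n+\cL'\dot\gamma_n$ tend to zero in norm. In particular $\dot\phi_n$ converges in $C^1$. So $\dot u_n$ converges weakly in $E$ to some $\dot u$.

Subtracting the two copies of \eqref{eq-E1} gives a linear equation for $(\dot{\mathbf z}_n,\dot\sigma_n)$. The coefficients of $\nabla\dot\sigma_n$ are bounded. The other coefficients are bounded by $C(|\nabla\sigma_n|+|\nabla\tilde\sigma_n|)$, which converges in $L^p$. Along a subsequence the gradients converge a.e. Since $D^*$ has full measure, all the coefficients converge a.e.\ to those of $\cL$. We can therefore pass to the weak limit, and we find $\cL\dot u+\cL'\dot\gamma=0$.

Lemma \ref{lem-V} gives $\dot\gamma=0$, and then $\dot u=0$ because $\Pi\dot u=0$. Consequently $(\partial_\sigma\tau)\dot\sigma_n\to0$ in $W^{1-1/p,p}$. Moreover,
\[
|(\dot\sigma_n)_{\bar z}|\leq\mu|(\dot\sigma_n)_z|+o(1)\big(|\nabla\dot\sigma_n|+|\nabla\sigma_n|+|\nabla\tilde\sigma_n|\big),
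\]
where the term $o(1)|\nabla\dot\sigma_n|$ comes from $\Psi_{\mathbf z_n}\to\mathrm{id}$. By \eqref{eq-apriori}, $\dot\sigma_n\to0$ in $W^{1,p}$. This contradicts the normalization and proves \eqref{eq-lipschitz}.

Let $\mathcal N\subset\mathcal K$ be the closure of the set of curves of the solutions in $\mathcal U$. Inequality \eqref{eq-lipschitz} passes to the closure of the set of pairs $(\Pi u,\gamma)$. This closure projects onto $\mathcal N$, because $\Pi u$ stays bounded. Hence $\mathcal N$ meets each affine space parallel to $\mathcal V$ in a Lipschitz image of a subset of $\R^\nu$. As $\dim\mathcal V=\nu+1$, the set $\mathcal N$ has empty interior.

There are countably many types, and the solutions of a given type form a second countable space. So countably many sets $\mathcal N$ cover all the nonplanar curves which admit a branched solution.
\end{proof}

\begin{theorem}\label{thm-generic}
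Let $f$ satisfy \eqref{eq-UE}-\eqref{eq-MT} and be smooth on $(0,+\infty)$. There is an open dense set $\mathcal O\subset\mathcal K$ with the following property. For every $\gamma\in\mathcal O$ there exists a conformal immersion $X\in C^{2,\alpha}(\Db,\R^3)$ which solves \eqref{eq-W} and maps $\partial D$ diffeomorphically onto the oriented curve $\gamma$.
\end{theorem}
\begin{proof}
Call $s$ a \textit{limit spinor} of $\gamma\in\mathcal K$ if it is a uniform limit of solutions $s_n$ of $\cP_3(\gamma_n,\cG_n)$, for some $\gamma_n\to\gamma$ in $C^\infty$ and some $\cG_n$ as in the proof of Theorem \ref{thm-plateau}. That proof shows that limit spinors exist. It also shows that a limit spinor without zeros in $\Db$ gives the required immersion, and that one with a zero is a branched solution.

Let $\mathcal O$ be the set of curves none of whose limit spinors has a zero in $\Db$. By Proposition \ref{prop-meagre}, $\mathcal O$ is dense. To see that it is open, suppose that curves $\gamma^j\notin\mathcal O$ converge to $\gamma\in\mathcal K$. For each $j$, pick a sufficiently late term of a sequence which defines a limit spinor of $\gamma^j$ with a zero. The chosen terms $s_j$ form an admissible sequence for $\gamma$, with $\min_{\Db}|s_j|\to0$. By Lemma \ref{lem-W1p}, a subsequence converges uniformly to a limit spinor of $\gamma$ with a zero. So $\gamma\notin\mathcal O$.
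\end{proof}

\begin{remark}\label{rem-sharp}
In Theorem \ref{thm-generic}, uniform ellipticity cannot be weakened to $f'<0$. Take $f(k)=-k/(1+k)$, so that every solution has $k_2>-1$. Consider the nonempty open set of curves $\gamma\in\mathcal K$ which are $C^2$-close to a doubly covered circle of radius $1/2$. They have curvature $\kappa>1$. Their Frenet frame, given by $T$ and the principal normal $\mathbf n$, is a contractible loop in $SO(3)$.

Suppose that such a curve bounds a $C^2$ immersion of $\Db$ solving \eqref{eq-W}. Along the boundary we have $\kappa\langle\mathbf n,N\rangle\geq k_2>-1$, so $N\neq-\mathbf n$. Hence the frame $(T,N)$ is homotopic to $(T,\mathbf n)$, and it is contractible. But it differs by one full turn about $N$ from the frame $(X_x/|X_x|,N)$, which extends over the disc. So it is not contractible, a contradiction.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, \textit{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.
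\bibitem{BGLZ} A. E. M. Barbieri, J. A. G\'alvez, Y. Lian, K. Zhang, \textit{Asymptotic behavior at infinity of Weingarten surfaces}, arXiv:2602.14651.
\bibitem{BR} E. F. Beckenbach, T. Rad\'o, \textit{Subharmonic functions and surfaces of negative curvature}, Trans. Amer. Math. Soc. 35 (1933).
\bibitem{Ben} A. Benedetti, \textit{The exterior Dirichlet problem for the Weingarten equation}, arXiv:2611.34376.
\bibitem{BN} L. Bers, L. Nirenberg, \textit{On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications}, Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali (Trieste, 1954), Cremonese, 1955.
\bibitem{BP} C. Bohle, U. Pinkall, \textit{Conformal deformations of immersed discs in $\R^3$ and elliptic boundary value problems}, arXiv:1301.3752.
\bibitem{BT} R. B\"ohme, A. J. Tromba, \textit{The index theorem for classical minimal surfaces}, Ann. of Math. 113 (1981).
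\bibitem{DJ} L. Desideri, R. Jakob, \textit{Immersed solutions of Plateau's problem for piecewise smooth boundary curves with small total curvature}, arXiv:1103.1340.
\bibitem{Dou} J. Douglas, \textit{Solution of the problem of Plateau}, Trans. Amer. Math. Soc. 33 (1931).
\bibitem{EM} J. M. Espinar, H. Mesa, \textit{Elliptic special Weingarten surfaces of minimal type in $\R^3$ of finite total curvature}, arXiv:1907.09122.
\bibitem{FGM} I. Fern\'andez, J. A. G\'alvez, P. Mira, \textit{Quasiconformal Gauss maps and the Bernstein problem for Weingarten multigraphs}, Amer. J. Math. 145 (2023).
\bibitem{FM} I. Fern\'andez, P. Mira, \textit{Elliptic Weingarten surfaces: singularities, rotational examples and the halfspace theorem}, Nonlinear Anal. 232 (2023).
\bibitem{Fr} T. Friedrich, \textit{On the spinor representation of surfaces in Euclidean 3-space}, J. Geom. Phys. 28 (1998).
\bibitem{Gia} M. Giaquinta, \textit{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.
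\bibitem{GS} B. Guan, J. Spruck, \textit{The existence of hypersurfaces of constant Gauss curvature with prescribed boundary}, J. Differential Geom. 62 (2002).
\bibitem{Gul} R. Gulliver, \textit{Regularity of minimizing surfaces of prescribed mean curvature}, Ann. of Math. 97 (1973).
\bibitem{Hor} L. H\"ormander, \textit{Linear partial differential operators}, Springer, 1963.
\bibitem{KS} R. Kusner, N. Schmitt, \textit{The spinor representation of surfaces in space}, arXiv:dg-ga/9610005.
\bibitem{MS} D. McDuff, D. Salamon, \textit{$J$-holomorphic curves and symplectic topology}, 2nd ed., American Mathematical Society, 2012.
\bibitem{Oss} R. Osserman, \textit{A proof of the regularity everywhere of the classical solution to Plateau's problem}, Ann. of Math. 91 (1970).
\bibitem{Rad} T. Rad\'o, \textit{On Plateau's problem}, Ann. of Math. 31 (1930).
\bibitem{ST} R. Sa Earp, E. Toubiana, \textit{Sur les surfaces de Weingarten sp\'eciales de type minimal}, Bol. Soc. Brasil. Mat. 26 (1995).
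\bibitem{SU} R. Schoen, K. Uhlenbeck, \textit{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. 18 (1983).
\bibitem{SY} M. Skopenkov, K. Yorov, \textit{Families of surfaces with constant ratio of principal curvatures and Plateau's problem}, arXiv:2510.14527.
\bibitem{Sma} S. Smale, \textit{An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87 (1965).
\bibitem{Smi} G. Smith, \textit{The Plateau problem for convex curvature functions}, arXiv:1008.3545.
\bibitem{TT} F. Tomi, A. J. Tromba, \textit{Extreme curves bound embedded minimal surfaces of the type of the disc}, Math. Z. 158 (1978).
\bibitem{Tro} A. J. Tromba, \textit{Degree theory on oriented infinite dimensional varieties and the Morse number of minimal surfaces spanning a curve in $\R^n$}, I, Trans. Amer. Math. Soc. 290 (1985); II, Manuscripta Math. 48 (1984).
\bibitem{Whi} B. White, \textit{The space of $m$-dimensional surfaces that are stationary for a parametric elliptic functional}, Indiana Univ. Math. J. 36 (1987).
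\end{thebibliography}

\end{document}
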